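\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{irmk}[ithm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\inv}{inv}

\title[The Hasse principle for surfaces of Picard rank one]{Transcendental obstructions to the Hasse principle on surfaces of general type in $\PP^3$}
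\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq 5$ we construct smooth surfaces of degree $d$ in $\PP^3_\Q$ that have geometric Picard rank one and violate the Hasse principle. For $d\geq 6$ the construction works over every number field. The Brauer group of these surfaces has order $2$ modulo constants, and the obstruction comes from an explicit transcendental quaternion algebra.

When $d$ is odd the surfaces have a zero-cycle of degree one, and their $d$-primary Brauer group gives no obstruction. Thus a question of Creutz and Viray, which has a positive answer for cubic surfaces, has a negative answer for smooth surfaces in $\PP^3$ of every larger odd degree.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety $X$ over a number field $k$ \textsf{violates the Hasse principle} if it has adelic points but no $k$-points. The usual way to prove this is to use the inclusions
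\[X(k)\subseteq X(\A_k)^{\Br}\subseteq X(\A_k)\]
and to show that the Brauer--Manin set in the middle is empty. A class in $\Br(X)$ is called \textsf{algebraic} if it dies on $\bar X=X_{\bar k}$, and \textsf{transcendental} if it survives.

This paper concerns smooth hypersurfaces. In dimension at least $3$ their Brauer groups are constant \cite[Appendix~A]{PV}, so dimension $2$ is the last in which a Brauer--Manin obstruction can occur. It does occur on cubic surfaces, beginning with Swinnerton-Dyer's example \cite{SD62}, whose norm form construction was adapted to higher degrees by Hirakawa \cite{Hir}. Algebraic obstructions, however, require extra divisor classes. By the Noether--Lefschetz theorem, a very general surface of degree $d\geq 4$ has Picard group generated by the hyperplane class $H$, and a surface with $\Pic(\bar X)=\Z H$ has no nonconstant algebraic Brauer class. This raises the problem of whether, in a given degree, such surfaces can violate the Hasse principle.

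Transcendental obstructions to the Hasse principle were first found by Harari \cite{Har}, on a threefold. For surfaces of geometric Picard rank one, they were constructed by Hassett and V\'arilly-Alvarado \cite{HVA} and by Berg and V\'arilly-Alvarado \cite{BVA}. Both papers treat K3 surfaces of degree $2$, obtain the Brauer class from an associated Fano fourfold, and use machine computation. We know of no published example in $\PP^3$ of any degree $d\geq 5$, that is, of general type. Our main result solves the problem over $\Q$ in all of these degrees.

\begin{ithm}\label{thm:main}
Let $k$ be a number field and let $d\geq 5$. If $d=5$, assume that $k$ has a place with residue field $\F_2$, as $\Q$ does. Then there is a smooth surface $X\subset\PP^3_k$ of degree $d$ such that
\begin{enumerate}[{\rm (i)}]
\item $\Pic(\bar X)=\Z H$;
\item $\Br(X)/\Br(k)\simeq\Z/2\Z$, generated by a transcendental class $\alpha$;
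\item $X(\A_k)\neq\emptyset$ and $X(\A_k)^\alpha=\emptyset$;
\item if $d$ is odd, $X$ has a zero-cycle of degree one.
\end{enumerate}
\end{ithm}

Creutz and Viray \cite[Question~1.1]{CV} asked whether a Brauer--Manin obstruction on a projective variety of degree $d$ is always given by the $d$-primary subgroup of the Brauer group. For cubic surfaces it is, by a theorem of Swinnerton-Dyer \cite{SD93}. Counterexamples are known among conic bundles over elliptic curves and blown-up rational surfaces \cite{CV}, curves \cite{CVV}, and K3 surfaces of degree $2$ \cite{GLN}. Theorem~\ref{thm:main} shows that Swinnerton-Dyer's theorem extends to no larger odd degree, even if the Picard group is as small as possible.

\begin{icor}\label{cor:degree}
For every odd $d\geq5$ there is a smooth surface $X\subset\PP^3_\Q$ of degree $d$, with $\Pic(\bar X)=\Z H$, such that
\[X(\A_\Q)^{\Br(X)[d^\infty]}=X(\A_\Q)\neq\emptyset\qquad\text{and}\qquad X(\A_\Q)^{\Br}=\emptyset.\]
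\end{icor}

The examples come in large linear families. Let $\OO$ be the ring of integers of $k$, use coordinates $(x:y:z:w)$ on $\PP^3$, and put $\Delta=w^2-4xy$. We measure densities in a lattice $\Lambda$ using the balls of a fixed norm on $\Lambda\otimes_\Z\R$.

\begin{ithm}\label{thm:density}
Let $k$ and $d$ be as in Theorem~\ref{thm:main}. There are a form $F_0$ of degree $d$ over $\OO$, and an $\OO$-module $\Lambda$ of rank at least $\binom{d-1}{3}$ consisting of forms of degree $d-3$ over $\OO$, such that the surface
\[F_0+z\Delta\, G=0\]
is smooth and satisfies {\rm (i)--(iv)} for a set of $G\in\Lambda$ of positive lower density.
\end{ithm}

In particular, among the $\asymp T^{\binom{d+3}{3}}$ quaternary forms of degree $d$ with integer coefficients bounded by $T$, the number defining such a surface is $\gg T^{\binom{d-1}{3}}$. The ratio of the two exponents tends to $1$ as $d$ grows.

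The class $\alpha$ comes from a single conic bundle on $\PP^3$, with discriminant $z\Delta=0$. We choose $F_0$ so that the degenerate conics split along the curve that $X$ cuts on the discriminant. Killing residues by splitting them is a familiar device in the rationality problem; see for example \cite{CTO}. As in \cite{HVA} and \cite{HHLV}, we evaluate the class at real places by testing a quadratic form for definiteness, and as in \cite{HHLV} we use smooth points of quadrics and Hensel's lemma at finite places. The module $\Lambda$ is designed so that this works at every odd prime outside a fixed finite set, however badly $X$ reduces there. We never need to know the primes of bad reduction.

We also need a Noether--Lefschetz theorem for a linear system with a base curve. Results of this kind are due to Lopez \cite{Lop} and Brevik--Nollet \cite{BN}. Our base curve is singular and is not cut out by forms of degree less than $d$, so we give a direct monodromy argument, which computes the Brauer group as well. We pass to number fields by Terasoma's method \cite{Ter}.

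\begin{irmk}
The construction does not cover quartics, or quintics over fields with no place of residue field $\F_2$. Parts (i) and (ii) use Hilbert irreducibility, so we do not certify them for any one numerical equation.
\end{irmk}

In Section~\ref{sec:surfaces} we define the surfaces and the class $\alpha$, and describe the singular members of the family. Section~\ref{sec:groups} computes the Picard and Brauer groups. In Section~\ref{sec:obstruction} we evaluate $\alpha$ at each place, and we prove the results above in Section~\ref{sec:proofs}.

\section{The surfaces $X_G$ and the Brauer class $\alpha$}\label{sec:surfaces}

Fix $d\geq5$, a nonzero element $\varpi\in\OO$, and $b\in\{1,\varpi\}$. These constants will be chosen in Section~\ref{sec:obstruction}. Let $D\subset\PP^3$ be the union of the plane $z=0$ and the cone $\Delta=0$, and let $U=\PP^3\smallsetminus D$.

\subsection{The family}\label{sec:family}
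The construction depends on the parity of $d$ and on auxiliary forms, which we denote collectively by $A$.

If $d=2m+1$, let $A=(A_1,A_2)$ be a pair of forms of degree $m$ in $\OO[x,y,w]$ such that $y^m$ has coefficient $1$ in $A_2$. Put
\begin{equation}\label{eq:odd}
F_0=xA_1^2+wA_1A_2+yA_2^2+\varpi b^2z(z+\varpi x)^{2m},\qquad I=(z,A_1,A_2).
\end{equation}
If $d=2m$, let $A\in\OO[x,y,z,w]$ be a form of degree $m$ in which $z^m$ has coefficient $1$. Put
\begin{equation}\label{eq:even}
F_0=A^2-b^2\Delta y^{d-2}+\varpi b^2zx^{d-1},\qquad I=(x,\Delta).
\end{equation}
In both cases $A$ ranges over the integral points of an affine space. Let $\Lambda$ be the degree $d-3$ part of the ideal $I\subset\OO[x,y,z,w]$. Since $I$ contains a linear form, the rank $n$ of $\Lambda$ is at least $\binom{d-1}{3}$. We regard $\Lambda\otimes k$ as an affine space $\A^n_k$. For a point $G$ of this space, set
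\[F_G=F_0+z\Delta G,\qquad X_G=\{F_G=0\}\subset\PP^3.\]
Write $\mathcal X\subset\PP^3\times\A^n$ for the total space. The curves
\[C_1=X_G\cap\{z=0\},\qquad C_2=X_G\cap\{\Delta=0\},\qquad C=X_G\cap D\]
do not depend on $G$. They miss the vertex $(0:0:1:0)$ of the cone.

Put $\theta=z$ if $d$ is odd and $\theta=\Delta$ if $d$ is even. We will often use that
\begin{equation}\label{eq:jets}
\text{$\Lambda$ contains $\theta$ times every form of degree $e$,}\qquad e=d-3-\deg\theta\geq1.
\end{equation}
So, on the locus $\theta\neq0$, the forms $G$ separate points and have arbitrary $1$-jets.

\begin{defn}\label{def:good}
We call $A$ \textsf{good} if the following hold over $\bar k$.
\begin{enumerate}[(a)]
\item The curves $C_1$ and $C_2$ are integral.
\item There is a finite set $\Sigma\subset C$ such that every $X_G$ is smooth along $C\smallsetminus\Sigma$. At each point of $\Sigma$, the surface $D$ is smooth, $\theta\neq0$, and $C$ has multiplicity $2$.
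\item If $d$ is odd, $A_1$, $A_2$ and $x$ have no common zero in the plane $z=0$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:good}
Every $A$ in a dense Zariski open subset of its parameter space is good.
\end{lem}

\begin{proof}
Condition (c) holds for general $A$. For the others we use two double covers. The plane is covered by $\PP^1\times\PP^1$ through
\begin{equation}\label{eq:cover}
(x,w,y)=(s_1s_2,\ s_1t_2+s_2t_1,\ t_1t_2).
\end{equation}
Here $\Delta=\eta^2$ with $\eta=s_1t_2-s_2t_1$, and the cover is \'etale where $\Delta\neq0$. The cone is covered by $\PP^2$ through
\[(x,w,y,z)=(s^2,\ 2st,\ t^2,\ -u^2/\varpi),\]
which is \'etale away from $z=0$ and the vertex.

We will show that on each cover $F_0=0$ becomes the sum of two distinct smooth irreducible curves, exchanged by the covering involution. This proves (a). It also shows that, over the \'etale locus, $C_i$ is singular only below the intersection of the two curves, where it has multiplicity $2$. Note that $X_G$ is smooth wherever $C_1$ or $C_2$ is.

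We use Bertini's theorem in the following form. On a smooth irreducible projective surface, let $V$ be a space of sections of a line bundle defining a generically finite rational map, and let $f_0$ be a section that vanishes at no base point of $V$. Then $f_0+f=0$ is smooth and irreducible for general $f\in V$.

\emph{Odd degree.} On the cover of the plane,
\[F_0=(s_1A_1+t_1A_2)(s_2A_1+t_2A_2).\]
The factors have different bidegrees, and Bertini's theorem applies to them as $A$ varies. Thus $C_1$ can be singular only where $\Delta=0$ or $A_1=A_2=0$. At these points $\Delta G=0$. Also $x\neq0$ there, by (c) and because $F_0(0,1,0,0)=1$. Hence $\partial F_G/\partial z=\varpi b^2(\varpi x)^{2m}\neq0$, and $X_G$ is smooth along all of $C_1$.

On the cover of the cone, $F_0=(R-buh)(R+buh)$, where
\[R=sA_1+tA_2,\qquad h=(\varpi s^2-u^2/\varpi)^m.\]
Here $R(s,t)$ is an arbitrary binary form of degree $d$ with $R(0,1)=1$. The curve $R=buh$ meets the line $s=0$ in $d$ distinct points, and it is smooth off that line if the coefficient of $s^d$ in $R$ is general. Being a smooth plane curve, it is then irreducible. Take $\Sigma$ to be the image of $\{R=h=0\}$. On this set $s\neq0$, so $z=-\varpi x\neq0$.

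\emph{Even degree.} The factorizations on the two covers are
\[(A-b\eta y^{m-1})(A+b\eta y^{m-1})\qquad\text{and}\qquad(A-bus^{d-1})(A+bus^{d-1}),\]
and Bertini's theorem applies to both. We may assume that $A(1,0,0,0)\neq0$. Take $\Sigma=\{z=y=A=0\}$, on which $\Delta=w^2\neq0$. At a point of $C_1$ with $\Delta=0$ we have $A=0$ and $y\neq0$, so the equation of $C_1$ has differential $-b^2y^{d-2}\,d\Delta\neq0$. The only remaining points to consider are those of $C_2$ with $x=w=0$. There $A=\Delta=G=0$ and $y\neq0$, so $\partial F_G/\partial x=4b^2y^{d-1}\neq0$.
\end{proof}

\subsection{Singular members}
Let $B\subset\A^n$ be the open set over which $X_G$ is smooth. By a node we mean an ordinary double point.

\begin{lem}\label{lem:nodes}
Suppose that $A$ is good. Then $B$ is nonempty. For a general point $G$ of any irreducible divisor in $\A^n_{\bar k}\smallsetminus B_{\bar k}$, the only singularity of $X_G$ is a single node.
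\end{lem}

\begin{proof}
By \eqref{eq:jets}, the linear system spanned by $F_0$ and $z\Delta\Lambda$ embeds $U$ as a locally closed subvariety of $\PP^n$. The surfaces $X_G\cap U$ are its hyperplane sections, and $\A^n$ is an affine chart of the dual projective space. The $G$ for which $X_G\cap U$ is singular lie in the dual variety of $U$, which is irreducible and proper. If it is a hypersurface, then by biduality its general point is a hyperplane tangent to $U$ at exactly one point, with nondegenerate Hessian \cite[Chapter~1]{GKZ}.

Any other singular point of $X_G$ is a point $P\in\Sigma$. Choose local coordinates $(a_1,a_2,c)$ at $P$ with $D=\{c=0\}$. Then
\[F_G=f(a_1,a_2)+c\,g_G(a_1,a_2,c),\]
where $f$ has multiplicity $2$ and, by \eqref{eq:jets}, the $1$-jet of $g_G$ is arbitrary. So $X_G$ is singular at $P$ exactly when $G$ lies on the affine hyperplane $g_G(P)=0$. For general $G$ on this hyperplane the tangent cone is $f_2(a_1,a_2)+c\,l(a_1,a_2,c)$, with $f_2\neq0$ and $l$ a general linear form. This quadric is nondegenerate whether $f_2$ has rank $1$ or $2$. Finally, the forms in $\Lambda\otimes\bar k$ that vanish at $P$ have no other common zero on $U\cup\Sigma$. By Bertini's theorem, $P$ is therefore the only singular point of $X_G$.
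\end{proof}

\subsection{The Brauer class $\alpha$}
Consider the ternary quadratic forms
\[Q=xT_1^2+wT_1T_2+yT_2^2+\varpi zT_3^2,\qquad Q'=T_1^2-\Delta T_2^2+\varpi xz\,T_3^2.\]
The conic bundle $Q=0$ is smooth over $U$, so it defines a class $\alpha\in\Br(U)[2]$. Where $xz\Delta\neq0$, completing the square shows that $Q$ is similar to $Q'$. Thus $\alpha$ is represented by the quaternion algebra
\[\left(\frac{w^2-4xy}{z^2},\ -\frac{\varpi x}{z}\right).\]
The next lemma controls both the residues of $\alpha$ on $X_G$ and its values at finite places. A vector over a local ring is \textsf{primitive} if one of its entries is a unit.

\begin{lem}\label{lem:hensel}
Let $(\mathcal R,\m)$ be a henselian local $\OO$-algebra in which $2\varpi$ is invertible. Let $G\in\Lambda\otimes\mathcal R$, and let $P\in\mathcal R^4$ be a primitive vector with
\[F_G(P)=0,\qquad (z\Delta G)(P)\in\m.\]
Then the form $Q$ at $P$ (if $d$ is odd), or the form $Q'$ at $P$ (if $d$ is even), has a primitive zero in $\mathcal R^3$.
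\end{lem}

\begin{proof}
We evaluate all forms at $P$. By Hensel's lemma, a nonsingular zero modulo $\m$ lifts to a primitive zero, and a unit that is a square modulo $\m$ is a square.

\emph{Odd degree.} Put $A_3=b(z+\varpi x)^m$ and $a=(A_1,A_2,A_3)$, so that $Q(a)=-z\Delta G\in\m$.

Suppose first that $A_3$ is a unit. If $\Delta G\in\m$, then $A_3^2+\Delta G/\varpi=c^2$ for a unit $c$, and $Q(A_1,A_2,c)=F_G=0$. Otherwise $\Delta$ and $G$ are units and $z\in\m$. Since $G$ lies in the ideal $(z,A_1,A_2)$, the vector $(A_1,A_2)$ is primitive. As $\Delta$ is a unit, $a$ is a nonsingular zero of $Q$ modulo $\m$.

Suppose next that $A_3\in\m$, so that $z\equiv-\varpi x$. If $x$ is a unit, then $(\varpi,0,1)$ is a nonsingular zero modulo $\m$. If $x\in\m$ and $w$ is a unit, then $(1,0,0)$ is one. If $x,w\in\m$, then $z\in\m$ and $F_G\equiv y^d$ is a unit, which is impossible.

\emph{Even degree.} Each of the following conditions gives a primitive zero of $Q'$.
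\begin{enumerate}[(1)]
\item If $w$ is a unit and $xy\in\m$, then $\Delta$ is a square.
\item If $y$ is a unit and $zG\in\m$, then $b^2y^{d-2}-zG=c^2$ for a unit $c$, and $Q'(A,c,bx^{m-1})=F_G=0$.
\item If $x$ is a unit and $\Delta G\in\m$, then $b^2x^{d-2}+\Delta G/(\varpi x)=c^2$ for a unit $c$, and $Q'(A,by^{m-1},c)=F_G=0$.
\end{enumerate}
If $x$ and $y$ are both units, then (2) or (3) holds. If $xy\in\m$ and (1) fails, then $w,\Delta\in\m$, and (3) holds unless $x\in\m$. In that last case $G\in\m$, because $G$ lies in the ideal $(x,\Delta)$, and the equation gives $A\in\m$. If $y$ were in $\m$, then $A\equiv z^m$ would be a unit. So $y$ is a unit, and (2) holds.
\end{proof}

\begin{prop}\label{prop:unramified}
If $G\in B(k)$, the restriction of $\alpha$ to $X_G\cap U$ extends to a class $\alpha\in\Br(X_G)[2]$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:hensel} to the completed local ring of $X_G$ at a generic point of $C$. The class $\alpha$ vanishes over its fraction field, so it has trivial residue there. The result follows from purity \cite[Section~3.7]{CTS}.
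\end{proof}

\section{The Picard and Brauer groups of $X_G$}\label{sec:groups}

In this section $A$ is good. We first work over $\C$, through an embedding $\bar k\subset\C$, and then specialize to $k$.

\subsection{The generic member}
Let $K=\C(\A^n)$ and let $X_K$ be the generic fiber of $\mathcal X_\C$. Fix a point $P_0\in C(\C)\smallsetminus\Sigma$. It gives a section of $\mathcal X_\C\to\A^n_\C$ lying in the smooth locus, and in particular a $K$-point of $X_K$. Let
\[\mathcal U=\mathcal X_\C\cap(U\times\A^n)_\C.\]
The equation $F_G(P)=0$ is affine-linear in $G$, and its linear part is nonzero for $P\in U$. So $\mathcal U\to U_\C$ is a Zariski locally trivial bundle of affine spaces. Homotopy invariance of $\Pic$ and of \'etale cohomology, together with the Kummer sequence, gives
\begin{equation}\label{eq:homotopy}
\Pic(\mathcal U)=\Pic(U_\C)=0,\qquad\Br(\mathcal U)=\Br(U_\C).
\end{equation}
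Now $U$ is the complement in $\A^3$ of the affine cone $\Delta=0$. The smooth locus of that cone has fundamental group $\Z/2\Z$, and $\Br(\A^3_\C)=0$. Taking the residue along the cone therefore shows that
\begin{equation}\label{eq:BrU}
\#\Br(U_\C)\leq2.
\end{equation}

Let $L$ be the second integral cohomology of a smooth complex fiber, let $M=L/\Z H$, and let $\Gamma\subset\GL(L)$ be the monodromy group of the family over $B(\C)$. The group $M$ is free because $H$ is primitive. Since $\A^n(\C)$ is simply connected, $\pi_1(B(\C))$ is generated by conjugates of small loops around the divisors in its complement. By Lemma~\ref{lem:nodes} and the Picard--Lefschetz formula, each such loop acts as a power of a reflection
\[s_\delta(\lambda)=\lambda+(\lambda\cdot\delta)\delta,\qquad\delta^2=-2,\quad\delta\cdot H=0,\]
where $\delta$ is the vanishing cycle of the node. Let $\mathcal V$ be the set of these vanishing cycles for which $s_\delta\in\Gamma$. Then the $s_\delta$ with $\delta\in\mathcal V$ generate $\Gamma$.

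\begin{prop}\label{prop:Pic}
We have $\Pic(X_{\bar K})=\Z H$.
\end{prop}

\begin{proof}
Identify $\Pic(X_{\bar K})$ with the $\Gamma$-stable sublattice $N\subset L$ of classes that remain of type $(1,1)$ under all parallel transports. The Galois action on it corresponds to the action of $\Gamma$.

We claim that no $\delta\in\mathcal V$ lies in $N\otimes\Q$. Take a small disc with coordinate $\tau$, transverse to the corresponding divisor in $\A^n$. By the Morse lemma with parameters, near the node the family is $u_1^2+u_2^2+u_3^2=\phi(\tau)$, where $\phi$ vanishes only at $\tau=0$. A form of degree $d-4$ that is nonzero at the node defines a holomorphic $2$-form $\omega_\tau$ on each smooth fiber. Locally,
\[\omega_\tau=\operatorname{Res}\frac{g(u,\tau)\,du_1\wedge du_2\wedge du_3}{u_1^2+u_2^2+u_3^2-\phi(\tau)},\qquad g(0,0)\neq0.\]
The cycle $\delta$ is the sphere $u\in\phi^{1/2}S^2$. Rescaling gives
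\[\int_\delta\omega_\tau=\pm\,\phi(\tau)^{1/2}\bigl(2\pi g(0,0)+o(1)\bigr),\]
which is nonzero for small $\tau\neq0$. So $\delta$ is not of type $(1,1)$ on these fibers, as claimed.

For $\lambda\in N$ we have $(\lambda\cdot\delta)\delta=s_\delta\lambda-\lambda\in N$, and hence $\lambda\cdot\delta=0$. Thus $\Gamma$ acts trivially on $N$. Since $X_K$ has a $K$-point, $\Pic(X_{\bar K})=\Pic(X_K)$. The group $\Pic(X_K\smallsetminus C_K)$ is a quotient of $\Pic(\mathcal U)=0$. So $\Pic(X_K)$ is generated by the integral curves $C_1$ and $C_2$, whose classes are $H$ and $2H$.
\end{proof}

\begin{prop}\label{prop:Br}
The group $(M\otimes\Q/\Z)^\Gamma$ has order at most $2$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:Pic} and the Kummer sequence, $M\otimes\Q/\Z=\Br(X_{\bar K})$. We first show that its invariant elements come from $\Br(X_K)$.

For each $\delta\in\mathcal V$ there is a class $\delta'\in H^\perp$ with $\delta\cdot\delta'=1$. Indeed, in the family of all smooth surfaces of degree $d$, the vanishing cycles generate $H^\perp$ and are conjugate up to sign \cite[Chapters~2 and~3]{Voi}. If a prime divided $\delta\cdot H^\perp$, it would therefore divide the whole intersection form on $H^\perp$. This is impossible, because $H^\perp$ has rank greater than one and cyclic discriminant group.

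Now let $\lambda\in L\otimes\Q/\Z$ have $\Gamma$-invariant image in $M\otimes\Q/\Z$. Then $(\lambda\cdot\delta)\delta\in H\otimes\Q/\Z$ for every $\delta\in\mathcal V$. Pairing with $\delta'$ gives $\lambda\cdot\delta=0$, so $\lambda$ itself is invariant. As $X_{\bar K}$ is simply connected and $X_K$ has a $K$-point, the Hochschild--Serre spectral sequence shows that $\lambda$ lifts to $H^2(X_K,\mu_r)$ for some $r$. Its image in $\Br(X_{\bar K})$ therefore comes from a class $\beta\in\Br(X_K)$. Subtracting a constant, we arrange that $\beta(P_0)=0$.

Let $\xi\in\A^n_\C$ be a point of codimension one, and let $Y$ be the smooth locus of the fiber over $\xi$. The geometric fiber is smooth or has one node. In either case $H^1(\bar Y,\Q/\Z)=0$. For the nodal case, note that the minimal resolution is simply connected, and that the class of the exceptional curve is primitive because it has square $-2$. The residue of $\beta$ along $Y$ lies in $H^1(Y,\Q/\Z)$, so it comes from $H^1(\kappa(\xi),\Q/\Z)$. Restricting to the section $P_0$ shows that it is zero.

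Hence $\beta$ is unramified at every codimension one point of $\mathcal U$. By purity it lies in $\Br(\mathcal U)$, which has order at most $2$ by \eqref{eq:homotopy} and \eqref{eq:BrU}.
\end{proof}

\subsection{Specialization}
We use two forms of Hilbert's irreducibility theorem. First, given a continuous representation $\pi_1^{\text{\'et}}(B)\to\GL_r(\Z_\ell)$, the points of $B(k)$ at which $\Gal(\bar k/k)$ fails to surject onto the image form a thin set \cite[Section~10.6]{Ser}. Second, a thin subset of $\A^n(k)$ meets the lattice $\Lambda$ in a set of density zero, by a theorem of Cohen \cite[Section~13.1]{Ser}.

Let $Z_\ell\subset B(k)$ be the thin set attached to the representation on $H^2(\bar X_G,\Z_\ell(1))$. For $G\in B(k)\smallsetminus Z_\ell$, the image of Galois in this representation contains $\Gamma$.

\begin{prop}\label{prop:specialize}
There are a form $G_1\in\Lambda$ and infinitely many finite places $v_1$ with the following property. For all $G\in\Lambda$ with $G\equiv G_1\pmod{v_1}$, outside a set of density zero, $X_G$ is smooth and
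\[\Pic(\bar X_G)=\Z H,\qquad\#\Br(\bar X_G)^{\Gal(\bar k/k)}\leq2.\]
\end{prop}

\begin{proof}
Let $G\in B(k)\smallsetminus Z_2$. A divisor class on $\bar X_G$ has a finite Galois orbit, and hence a finite $\Gamma$-orbit. By Deligne's theorem of the fixed part \cite[Section~4.1]{Del71}, applied on a finite cover of $B$, it remains of type $(1,1)$ on every fiber. Proposition~\ref{prop:Pic} gives $\Pic(\bar X_G)=\Z H$. Therefore
\[\Br(\bar X_G)[\ell^\infty]=M_\ell\otimes\Q_\ell/\Z_\ell,\qquad M_\ell=H^2(\bar X_G,\Z_\ell(1))/\Z_\ell H.\]
If also $G\notin Z_\ell$, Proposition~\ref{prop:Br} shows that the Galois invariants of this group have order at most $2$, and so vanish when $\ell$ is odd. This deals with any finite set of primes $\ell$. The congruence condition will deal with all the others.

By Proposition~\ref{prop:Br}, the group $\Gamma$ fixes no nonzero vector of $M\otimes\Q\simeq H^\perp\otimes\Q$. So $\mathcal V$ contains a basis $\delta_1,\dots,\delta_r$ of that space. By linear independence, a vector fixed by $\gamma=s_{\delta_1}\cdots s_{\delta_r}$ is orthogonal to every $\delta_i$. Hence $\det(1-\gamma\mid M)\neq0$.

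Choose $G_1\in\Lambda\cap B(k)$ outside $Z_2$. By Chebotarev's theorem there are infinitely many places $v_1\nmid2$ at which $F_{G_1}$ has smooth reduction and
\[c=\det(1-\mathrm{Frob}_{v_1}\mid M_2)\neq0.\]
The number $c$ is rational and is unchanged when $2$ is replaced by any prime $\ell$ invertible at $v_1$ \cite{Del74}. It depends only on the reduction of the surface. So if $G\equiv G_1\pmod{v_1}$, then Frobenius fixes no nonzero vector of $M_\ell/\ell$, for all $\ell$ outside a finite set that does not depend on $G$.
\end{proof}

\section{An obstruction to the Hasse principle}\label{sec:obstruction}

\subsection{Setup}
For $G\in B(k)$, the set $X_G(\A_k)^\alpha$ consists of the adelic points $(P_v)$ with $\sum_v\inv_v\alpha(P_v)=0$. It contains $X_G(k)$ by global reciprocity. We will arrange that the local invariant is identically $\frac12$ at one place $v_0$ and identically $0$ at all others.

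If $d=5$, let $v_0$ be a place with residue field $\F_2$. If $d\geq6$, let $v_0$ be any finite place of odd residue characteristic. Choose a totally positive $\varpi\in\OO$ with $v_0(\varpi)=1$, and put
\[b=1\quad\text{if }d=5,\qquad b=\varpi\quad\text{if }d\geq6.\]
Let $S$ be the set of finite places other than $v_0$ that divide $2\varpi$. For a finite place $v$, write $\Lambda_v=\Lambda\otimes_\OO\OO_v$.

Evaluation of $\alpha$ is locally constant on $X_G(k_v)$, and the points with $xz\Delta\neq0$ are dense. So it suffices to evaluate $\alpha$ at those points. There $\alpha$ vanishes if and only if $Q$, or equivalently $Q'$, is isotropic over $k_v$.

\begin{lem}\label{lem:points}
Let $v$ be a finite place and let $\mathfrak a\subseteq\OO_v$ be a nonzero ideal. Suppose that there is a vector $P\in\OO_v^4$ at which $z\Delta$ is a unit and $F_0(P)\in\mathfrak a$. Then the set of $G\in\mathfrak a\Lambda_v$ for which $X_G$ has a smooth $k_v$-point is open and nonempty.
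\end{lem}

\begin{proof}
Openness follows from the implicit function theorem. The form $\theta z^e\in\Lambda$ is a unit at $P$, so some multiple $G\in\mathfrak a\Lambda_v$ of it has $F_G(P)=0$. If $X_G$ is singular at $P$, add $\theta z^{e-1}l$ to $G$, where $l\neq0$ is a linear form with coefficients in $\mathfrak a$ that vanishes at $P$.
\end{proof}

\subsection{Evaluation away from $v_0$}
Consider the closed convex cone
\[\mathcal K=\{(x,y,z,w)\in\R^4: x,y,z\geq0,\ \Delta\leq0\}.\]
At a real place $v$, we impose the following condition on $A$.
\begin{enumerate}
\item[$(*)$] If $d$ is odd, $A_1$ is positive at every point of $\mathcal K$ with $(x,y,w)\neq0$. If $d$ is even, $A(0,1,0,1)>0>A(0,1,0,2)$.
\end{enumerate}
This defines a nonempty open cone in the space of free coefficients of $A$.

\begin{prop}\label{prop:away}
Let $v\neq v_0$ be a place of $k$, and consider forms $G\in\Lambda\cap B(k)$.
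\begin{enumerate}[{\rm (i)}]
\item If $v$ is finite and not in $S$, then $\alpha$ vanishes on $X_G(k_v)$ for every $G$.
\item If $v\in S$, then $\alpha$ vanishes on $X_G(k_v)$ for all $G$ in some neighborhood of $0$ in $\Lambda_v$.
\item If $v$ is real and $(*)$ holds, there is a nonempty open cone $\Omega_v\subset\Lambda\otimes_\OO k_v$ such that, for $G\in\Omega_v$, the set $X_G(k_v)$ is nonempty and $\alpha$ vanishes on it.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Represent a point by a primitive vector in $\OO_v^4$. If $z\Delta$ is a unit, then $Q$ reduces to a smooth conic over a finite field, so it is isotropic. Otherwise Lemma~\ref{lem:hensel} applies with $\mathcal R=\OO_v$.

(ii) Let $P$ be a $k_v$-point of the surface $F_0=0$, which may be singular. Apply Lemma~\ref{lem:hensel} to the henselization of the local ring of $\mathcal X_{k_v}$ at $(P,0)$, with the universal point and the universal $G$. The coefficients of $G$ lie in the maximal ideal, so the hypothesis holds. The resulting primitive zero is defined on an \'etale neighborhood that has a $k_v$-point over $(P,0)$. \'Etale maps are open on $k_v$-points. Hence $Q$ or $Q'$ is isotropic throughout a neighborhood of $(P,0)$ in $\mathcal X(k_v)$. Since $\PP^3(k_v)$ is compact, the union of these neighborhoods contains $X_G(k_v)\times\{G\}$ for all sufficiently small $G$.

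(iii) There is a nonempty open cone $\Omega_v$ of forms $G$ with $G\leq0$ on $\mathcal K$. For odd $d$, take the forms that are negative on $\mathcal K\smallsetminus\{0\}$; one of them is $-A_1(x+y)^{m-2}-z^{d-3}$. For even $d$, take the forms $xG'+\Delta G''$ with $G'<0<G''$ on $\mathcal K\smallsetminus\{0\}$. This is the image of a nonempty open cone under a linear surjection onto $\Lambda\otimes_\OO k_v$.

A point at which $Q$ is definite has a representative with $x,y,z>0$ and $\Delta<0$. There $F_0>0$, by \eqref{eq:odd} and \eqref{eq:even}, and $z\Delta G\geq0$. So the point does not lie on $X_G$, and $\alpha$ vanishes on $X_G(k_v)$.

A surface of odd degree has real points. For even $d$, condition $(*)$ gives a zero $(0,1,0,w)$ of $A$ with $1<w<2$, at which $F_G=-b^2w^2<0$. Since $F_G(0,0,1,0)=1$, the form $F_G$ has a nontrivial real zero.
\end{proof}

\subsection{Evaluation at $v_0$}

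\begin{prop}\label{prop:v0}
There is a nonempty $v_0$-adic open set of integral parameters $A$ with the following property. For each such $A$, there is a nonempty open subset $W\subset\Lambda_{v_0}$ such that, for $G\in W\cap B(k)$, the set $X_G(k_{v_0})$ is nonempty and $\inv_{v_0}\alpha=\frac12$ on all of it.
\end{prop}

\begin{proof}
Write $v=v_0$ and let $\kappa$ be the residue field. It suffices to show that local points exist, and that each of them has integral coordinates for which
\begin{equation}\label{eq:aniso}
z\text{ is a unit and }xT_1^2+wT_1T_2+yT_2^2\text{ is anisotropic over }\kappa.
\end{equation}
Indeed, the binary form is then anisotropic over $k_v$ and its nonzero values have even valuation, whereas those of $\varpi zT_3^2$ have odd valuation. So $Q$ is anisotropic. For odd $d$ we write $\Phi=xA_1^2+wA_1A_2+yA_2^2$.

\emph{Case 1: $d$ is even.} Choose a point $\bar P\in\PP^3(\kappa)$ satisfying \eqref{eq:aniso}. Since $m\geq3$, there is a ternary form of degree $m$ over $\kappa$ with no nontrivial zero: restrict the norm form of the extension of degree $m$ to a subspace. Composing with the projection from $\bar P$ gives a quaternary form whose only zero in $\PP^3(\kappa)$ is $\bar P$. It is nonzero at $(0:0:1:0)$, so we may scale it so that $z^m$ has coefficient $1$. We require $A$ to reduce to this form.

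For $G\in\varpi\Lambda_v$ we have $F_G\equiv A^2\pmod\varpi$, so every local point reduces to $\bar P$. Lemma~\ref{lem:points}, applied with $\mathfrak a=(\varpi)$ to a lift of $\bar P$, provides $W$.

\emph{Case 2: $d\geq7$ is odd.} We use the cover \eqref{eq:cover}. Let $E$ be any form of bidegree $(m+1,m)$ over $\OO_v$, and let $E^\sigma$ be obtained from it by exchanging the two pairs of variables. Then
\[A_1=\frac{t_2E-t_1E^\sigma}{\eta},\qquad A_2=\frac{s_1E^\sigma-s_2E}{\eta}\]
are symmetric integral forms of bidegree $(m,m)$, and hence forms of degree $m$ in $\OO_v[x,y,w]$. They satisfy $s_1A_1+t_1A_2=E$ and $\Phi=EE^\sigma$. The coefficient of $y^m$ in $A_2$ is that of $t_1^{m+1}t_2^m$ in $E$.

One of $m,m+1$ is odd and at least $3$, and the other is $2j$ with $j\geq2$. Choose binary forms $f(s,t)$ and $q(s,t)$ over $\OO_v$, monic in $t$ and irreducible modulo $\varpi$, where $f$ has that odd degree and $q$ has degree $2$. Let $f_1,f_2$ be the forms $f,q^j$, ordered so that $\deg f_1=m+1$. We require $A$ to correspond to a form
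\[E\equiv f_1(s_1,t_1)f_2(s_2,t_2)+\varpi s_1^{m+1}s_2^m\pmod{\varpi^2}.\]

A primitive vector $(x,y,w)\in\OO_v^3$ can be written as in \eqref{eq:cover}, with primitive pairs $(s_i,t_i)$ over an extension of $k_v$ of degree at most $2$. The form $f$ is a unit at both pairs. So is $q$, unless the pairs reduce to its two conjugate roots. In that case the extension is unramified, the $s_i$ are units, and $E$ and $E^\sigma$ both have valuation $1$ because $j\geq2$. Thus
\[v(\Phi)\in\{0,2\}.\]
The value $2$ occurs, and only where $xT_1^2+wT_1T_2+yT_2^2$ is anisotropic over $\kappa$.

Let $G\in\varpi^2\Lambda_v$, and scale a local point of $X_G$ so that $(x,y,w)$ is primitive. This is possible because the vertex is not on $X_G$. We compare valuations in
\[\Phi+\varpi^3z(z+\varpi x)^{2m}+z\Delta G=0.\]
If $i=v(z)<0$, the middle term has valuation $3+di$. This is negative, and smaller than the lower bound $2+(d-2)i$ for the valuation of the last term, which is impossible. If $v(z)>0$, the last two terms have valuation at least $3$, which is also impossible. So $z$ is a unit, and then $v(\Phi)=2$. This proves \eqref{eq:aniso}. Lemma~\ref{lem:points}, applied with $\mathfrak a=(\varpi^2)$ to a vector with $z=1$ and $v(\Phi)=2$, provides $W$.

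\emph{Case 3: $d=5$.} Now $\kappa=\F_2$. We require that, modulo $\varpi$,
\[A_1\equiv x^2+xw+w^2+xy+yw,\qquad A_2\equiv y^2+yw+w^2+xw,\]
and we take $W=A_1+z(y+w)+\varpi\Lambda_v$. The values on $\PP^2(\F_2)$ are
\[\begin{array}{c|ccccccc}
xyw&100&010&110&001&101&011&111\\\hline
A_1&1&0&0&1&1&0&1\\
A_2&0&1&1&1&0&1&0\\
\Phi&1&1&1&1&1&1&1
\end{array}\]
If a primitive vector reduces to the vertex, then $\Phi$ and $\Delta$ are divisible by $\varpi^2$, so $v(F_G)=1$. At every other point of $\PP^3(\F_2)$ we have $F_G=1+zw^2G$. When $z=w=1$, the table shows that $G$ takes the same values as $xy$. Hence every local point reduces to $(1:1:1:1)$, which satisfies \eqref{eq:aniso}. At that point $F_G=0$ and $\partial F_G/\partial z=1$ in $\F_2$, so local points exist by Hensel's lemma.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:density}]
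We first choose $A$. For $v\in S$, the integral $v$-adic parameters for which $C_1$ has a smooth $k_v$-point form an open set. This set is nonempty. For odd $d$, take $A=(x^m,y^m)$ and the point $(1:-1:0:0)$. For even $d$, take $A=z^m+bwy^{m-1}$, so that $C_1$ has equation $4b^2xy^{d-1}=0$.

Together with Proposition~\ref{prop:v0}, this gives nonempty congruence conditions on $A$ at the places of $S\cup\{v_0\}$. Condition $(*)$ at the real places defines a nonempty open cone. The points of a lattice coset in such a cone are Zariski dense. So by Lemma~\ref{lem:good} there is a good $A$ over $\OO$ satisfying all these conditions. This fixes $F_0$ and $\Lambda$.

The curve $C_1$ is geometrically integral. By the Weil bounds and Hensel's lemma, the set $S'$ of finite places $v\neq v_0$ with $C_1(k_v)=\emptyset$ is finite. It is disjoint from $S$ by construction. Choose $G_1$ and $v_1\notin S\cup S'\cup\{v_0\}$ as in Proposition~\ref{prop:specialize}. We impose the following conditions on $G\in\Lambda$.
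\begin{itemize}
\item At $v_0$, it lies in the set $W$ of Proposition~\ref{prop:v0}.
\item At $v\in S$, it lies in the neighborhood of $0$ from Proposition~\ref{prop:away}(ii).
\item At $v\in S'$, the surface $X_G$ has a smooth $k_v$-point. This is a nonempty open condition, by Lemma~\ref{lem:points} with $P=(0,0,1,1)$ and $\mathfrak a=\OO_v$.
\item At $v_1$, it is congruent to $G_1$.
\item At each real place $v$, it lies in $\Omega_v$.
\end{itemize}
These conditions hold on the intersection of a coset of a finite index sublattice with a nonempty open cone, and hence on a set of positive lower density. We discard the set of density zero in Proposition~\ref{prop:specialize}, and let $X=X_G$ for one of the remaining $G$.

Then $X$ is smooth and satisfies (i). It has points at $v_0$, at the places of $S'$ and at the real places by the choice of $G$. It has points at the other finite places because it contains $C_1$. By Propositions~\ref{prop:away} and~\ref{prop:v0}, the invariants of $\alpha$ sum to $\frac12$ at every adelic point. This proves (iii), and shows that $\alpha$ is not constant.

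Since $H^1(k,\Pic(\bar X))=H^1(k,\Z)=0$, the Hochschild--Serre spectral sequence embeds $\Br(X)/\Br(k)$ in $\Br(\bar X)^{\Gal(\bar k/k)}$. That group has order at most $2$, which gives (ii).

Finally, let $d=2m+1$. By Definition~\ref{def:good}(c), the scheme $z=A_1=A_2=0$ is finite of degree $m^2$, and it lies on $X$. A line cuts out a zero-cycle of degree $2m+1$ on $X$. These two degrees are coprime, which proves (iv).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Take $X$ from Theorem~\ref{thm:main} with $k=\Q$. By (ii), every class of odd order in $\Br(X)$ is constant, and so it is orthogonal to every adelic point. The remaining assertions are (i) and (iii).
\end{proof}

\end{document}
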